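# Homotopy types of smooth Berkovich spaces and a conjecture of Cartwright

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Cartwright's conjecture that the dual complex of a semistable degeneration is never homotopy equivalent to a closed surface of negative Euler characteristic. More generally, let $X$ be a smooth variety over an algebraically closed non-archimedean field of any characteristic. We show that the Berkovich space $X^{\rm an}$ has a finite simplicial model on which products of harmonic forms are harmonic. Hence $X^{\rm an}$ is formal, and its rational cohomology embeds in a product of exterior algebras. A nonlinear version of the argument shows that the closed nonpositively curved manifolds with the homotopy type of some $X^{\rm an}$ are exactly the flat ones. It also shows that every complex representation of $\pi_1(X^{\rm an})$ deforms to a unitary one.

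## 1. Introduction

Let $K$ be an algebraically closed field, complete for a nontrivial non-archimedean absolute value, with valuation ring $K^\circ$. Let $X$ be a smooth connected $K$-variety of dimension $n$, not necessarily proper. If $X$ has a proper strictly semistable model, then $X^{\rm an}$ deformation retracts onto the dual complex of the special fibre [Be99]. We ask which homotopy types arise as $X^{\rm an}$. Throughout, "homotopy type" means weak homotopy type, and manifolds are connected.

### Previous results

Every finite connected graph arises from a curve. Kollár [Kol] showed that every finite simplicial complex is the dual complex of a simple normal crossing divisor, but his divisors need not be fibres of degenerations. Strong restrictions are known for special classes, such as rationally connected or hyperkähler varieties in residue characteristic zero [dFKX, KLSV].

Without assumptions on the type of $X$, the best obstruction I know is due to Cartwright [Ca1]. He proved that the dual complex of a degeneration of *surfaces* cannot be *homeomorphic* to a closed surface of negative Euler characteristic. He also excluded such surfaces with certain "fins and ornaments" attached. He conjectured that "homeomorphic" can be replaced by "homotopy equivalent". To my knowledge this has remained open.

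In a related direction, Petrov and Zavyalov [PZ] prove formality of the étale and de Rham cohomology algebras of smooth proper $p$-adic rigid spaces that satisfy the weight–monodromy conjecture. Formality alone cannot settle Cartwright's conjecture, since closed surfaces are formal.

### New results

**Theorem 1 (Cartwright's conjecture).** Let $\mathcal X$ be a proper strictly semistable scheme over a rank-one valuation ring with algebraically closed residue field. Assume its generic fibre is smooth and geometrically irreducible, of any dimension. Then the dual complex of $\mathcal X$ is not homotopy equivalent to a closed surface of negative Euler characteristic. It does not even have such a surface as a homotopy retract.

The remaining theorems hold for every $K$ and $X$ as above. They assume neither semistable reduction nor the weight–monodromy conjecture.

**Theorem 2.** The space $X^{\rm an}$ is formal over $\mathbb Q$. The graded ring $H^*(X^{\rm an},\mathbb Q)$ embeds in a finite product of copies of $\bigwedge^*\mathbb Q^n$.

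**Theorem 3.** Suppose $X^{\rm an}$ has the homotopy type of a closed $d$-manifold $M$.

1. If $M$ is orientable, the graded ring $H^*(M,\mathbb Q)$ embeds in $\bigwedge^*\mathbb Q^d$. In particular $b_p(M)\le\binom dp$.
2. If $\pi_1(M)$ is infinite, all $L^2$-Betti numbers of $M$ vanish. In particular $\chi(M)=0$.

Products of Tate curves attain the bounds in (1). Part (1) also excludes simply connected formal manifolds, such as the 4-manifold underlying a K3 surface.

**Theorem 4.** Let $M$ be a closed Riemannian $d$-manifold of nonpositive sectional curvature, and let $g:X^{\rm an}\to M$ be continuous. Homology may be taken with any constant coefficients.

1. If $M$ is not flat, then $g$ is zero on $H_d$.
2. If the curvature is negative, then $\pi_1(g)$ factors through a free group, and $g$ is zero on $H_p$ for all $p\geq2$.
3. $M$ has the homotopy type of the analytification of a smooth $K$-variety if and only if $M$ is flat. In that case the variety can be taken projective.

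**Theorem 5.** Let $\Gamma=\pi_1(X^{\rm an})$. Let $G$ be $\mathrm{GL}_r(\mathbb C)$ or a connected semisimple Lie group with finite centre. Then every connected component of $\operatorname{Hom}(\Gamma,G)$ contains a representation with relatively compact image.

Consequently $\Gamma$ is not a lattice in a connected simple real Lie group with finite centre and real rank at least two. For example, $\Gamma\not\cong\mathrm{SL}_3(\mathbb Z)$.

### Method and credit

The method parallels the canonical splitting of Betts and Litt [BL]. They single out lifts of maps of graded pieces by an explicit condition on monodromy. Weight–monodromy gives existence and uniqueness of the lift, and the Leibniz rule makes the condition stable under tensor products. The resulting splitting is therefore multiplicative.

We construct a similar splitting of the surjection from cocycles to cohomology on a dual complex $\Delta$. For a strictly semistable model, $H^p(\Delta,\mathbb Q_\ell)$ is the corner $E_2^{p,0}$ of the weight spectral sequence [RZ]. The opposite corner $E_2^{-p,2p}$ consists of the cocycles killed by the Gysin map. The monodromy map $N^p$ sends such a cocycle to its class [Liu, §4]. So the extreme case of weight–monodromy gives each class a canonical representative. We prove this case directly, allowing Hilbert space coefficients, and then prove a Leibniz rule for the Gysin condition. The spectral sequence itself is not needed.

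The positivity argument is of a familiar kind [RZ, Ga], and I do not claim its constant-coefficient case as new. A degree-one precursor is [Ca2, Theorem 4.7]. The passage from multiplicative representatives to Betti number bounds follows [Kot, BM]. Section 6 uses the discrete harmonic maps of [Wa, IN], and is modelled on the Kähler theory of Siu, Sampson and Simpson [Sa, Si].

## 2. Intersection structures

Let $\Sigma$ be a finite simplicial complex. Simplices are nonempty sets of vertices. Take one variable $x_v$ for each vertex, let $\mathfrak m\subset\mathbb R[x_v]$ be the ideal they generate, and put $x_\sigma=\prod_{v\in\sigma}x_v$.

Given a linear map $I:\mathfrak m\to\mathbb R$, call a linear form $\lambda=\sum a_vx_v$ **null at** a simplex $\tau$ if $I(x_\tau\lambda P)=0$ for every polynomial $P$. A form null at $\tau$ is null at every simplex containing $\tau$.

**Definition.** An **intersection structure** on $\Sigma$ is a linear map $I:\mathfrak m\to\mathbb R$, rational on monomials, satisfying:

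- **(I1)** $I$ vanishes on monomials whose support is not a simplex, and $m(\sigma):=I(x_\sigma)>0$ for every simplex $\sigma$.
- **(I2)** $I(P\sum_vx_v)=0$ for all $P\in\mathfrak m$.
- **(I3)** If $\tau$ is a simplex and $\lambda$ is a linear form with $I(x_\tau\lambda)=0$, then $I(x_\tau\lambda^2)\le0$. If equality holds, then $\lambda$ is null at $\tau$.

Condition (I3) extends to linear forms with coefficients in a real Hilbert space, with $\lambda^2$ replaced by $\langle\lambda,\lambda\rangle=\sum\langle a_v,a_w\rangle x_vx_w$. To see this, expand in an orthonormal basis of the span of the coefficients.

An intersection structure lifts to any finite covering of $\Sigma$. Give a monomial supported on a simplex the value of its image, and give the other monomials the value zero. The axioms persist because $I(x_\tau P)$ depends only on the closed star of $\tau$, and closed stars lift isomorphically.

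**Proposition 2.1.** Let $\mathcal X$ be a projective strictly semistable scheme of relative dimension $n$ over a complete discrete valuation ring $R$. Assume its strata are geometrically connected, and let $\Delta$ be its dual complex. Let a finite group $\Phi$ act on $\mathcal X$ over $R$. Then $|\Delta|/\Phi$ has a triangulation of dimension at most $n$ carrying an intersection structure.

*Proof.* Blowing up a stratum replaces the dual complex by a stellar subdivision. Blow up the strata, or their strict transforms, in order of increasing dimension. This operation is $\Phi$-equivariant and produces the barycentric subdivision. The new scheme is regular and projective. Its reduced special fibre has simple normal crossings, with smooth geometrically connected strata.

Perform this operation three times, keeping the notation $\mathcal X,\Delta$. After the first subdivision, $\Delta$ is a simplicial complex. After two more, the action is regular in the sense of [Br, §III.1]. Thus $\Sigma=\Delta/\Phi$ is a simplicial complex whose vertices are the orbits of vertices. The simplices over a given simplex of $\Sigma$ map bijectively to it and form one orbit.

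Write the special fibre as $\sum_vD_v$, where $D_v=N_vY_v$ and the $Y_v$ are its reduced components. Choose an ample line bundle $L$ with $\Phi$-invariant class. Using intersection numbers of vertical divisors, define
$$I(x_{v_0}\cdots x_{v_r})=(D_{v_0}\cdots D_{v_r}\cdot L^{n-r})\qquad(r\le n),$$
and let $I$ vanish on monomials of degree greater than $n+1$.

Let $Y_\tau=\bigcap_{v\in\tau}Y_v$, which has dimension $e=n-\dim\tau$. For $P$ homogeneous of degree $j\le e$, transversality gives
$$I(x_\tau P)=\Big(\prod_{v\in\tau}N_v\Big)\,\big(P(D)\cdot L^{e-j}\big)_{Y_\tau}.$$
Ampleness gives (I1). Condition (I2) holds because $\sum D_v$ is principal.

If $e\le1$, condition (I3) holds for degree reasons. If $e\ge2$, use the Hodge index theorem [Kl, §7]: the form $(D^2\cdot L^{e-2})$ is negative definite on the numerical classes of real divisors $D$ on $Y_\tau$ with $(D\cdot L^{e-1})=0$. This gives the inequality in (I3). In the case of equality, $\lambda(D)|_{Y_\tau}$ is numerically trivial, so $\lambda$ is null at $\tau$.

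Finally, for an orbit $\bar v$ put $y_{\bar v}=\sum_{v\in\bar v}x_v$, and define $\bar I(P)=I(P(y))$. Then $\bar I$ satisfies (I2) and vanishes on monomials not supported on a simplex of $\Sigma$. If $\tau$ lies over $\bar\tau$, regularity and $\Phi$-invariance give
$$\bar I(x_{\bar\tau}P)=|\Phi\tau|\cdot I(x_\tau P(y)).$$
So (I1) and (I3) hold for $\bar I$. ∎

## 3. From smooth varieties to intersection structures

Let a finite group $\Phi$ act on a scheme $X'$ of finite type over a field. Say that $(X',\Phi)$ **covers** a variety $X$ if there are dense affine opens $U'\subset X'$ and $U\subset X$, with $U'$ stable under $\Phi$, and a finite universal homeomorphism $U'/\Phi\to U$. This notion is stable under field extension. Over $K$ it gives a homeomorphism $U'^{\rm an}/\Phi\cong U^{\rm an}$.

A **nodal tower** is a sequence $\mathcal X_n\to\cdots\to\mathcal X_0=\operatorname{Spec}K^\circ$ of projective nodal curves, each with smooth geometrically irreducible generic fibre. It is a poly-stable fibration in Berkovich's sense, with normal generic fibre.

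We use three published results.

**(A)** (de Jong [dJ]; see [Be99, Lemma 9.2].) Every integral $K$-variety is covered by the generic fibre of a nodal tower, with a finite group acting on the tower over $K^\circ$.

**(B)** (de Jong, Gabber, Vidal [Vi, Proposition 4.4.1]; see [Zh, Lemme 3.8].) Let $F$ be a complete discretely valued field. After a finite extension of $F$, any geometrically integral $F$-variety is covered by the generic fibre of a projective strictly semistable $F^\circ$-scheme with a finite group action over $F^\circ$. (The references allow the group to act on the field extension. Take the kernel of that action.)

**(C)** (Berkovich [Be99, §§5–8, especially Theorem 8.1 and Corollary 8.4].) Let $\mathcal X/K^\circ$ be a nodal tower, or a proper strictly semistable scheme with smooth generic fibre, with an action of a finite group $\Phi$. There is a finite complex $\Delta$ attached functorially to the special fibre of the tower or scheme. It is unchanged by extension of the algebraically closed residue field, and it is the dual complex in the semistable case. For every dense $\Phi$-stable open $U'\subset\mathcal X_K$, the space $U'^{\rm an}/\Phi$ deformation retracts onto a copy of $|\Delta|/\Phi$.

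We also need birational invariance. This is known (compare [HL]), but we include a proof.

**Lemma 3.1.** If $X$ is smooth and $U\subset X$ is a dense open, then $U^{\rm an}\to X^{\rm an}$ is a weak equivalence.

*Proof.* Remove the complement one smooth closed stratum at a time. So we may assume that $Z=X\setminus U$ is smooth of pure codimension $c\geq1$. By McCord's theorem [Mc, Theorem 6], it suffices to find a basis of open sets $W\subset X^{\rm an}$ for which $W\setminus Z^{\rm an}\to W$ is a homotopy equivalence. Only points $z\in Z^{\rm an}$ need attention.

Zariski locally, $X$ is affine with an étale map to $\mathbb A^{n-c}\times\mathbb A^c$, and $Z$ is the preimage of $\mathbb A^{n-c}\times0$. The two projections from $X\times_{\mathbb A^n}(Z\times\mathbb A^c)$ are étale and restrict to the identity on the diagonal copy of $Z$. They induce isomorphisms of completed residue fields at $z$, so they are local analytic isomorphisms there [Be93, Theorem 3.4.1]. We may therefore assume $(X,Z)=(Z\times\mathbb A^c,Z\times0)$.

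Let $T_1,\dots,T_c$ be the coordinates on $\mathbb A^c$. For an open neighbourhood $V$ of $z$ in $Z^{\rm an}$ and $r>0$, let $W$ be the set of points over $V$ with all $|T_i|<r$. These sets form a neighbourhood basis at $z$. For $0\le s\le r/2$, define $h_s$ by the Gauss seminorm
$$|f(h_s(x))|=\max_\nu|\partial_\nu f(x)|\,s^{|\nu|},\qquad f\in\mathcal O(Z)[T],$$
where the $\partial_\nu$ are the Hasse derivatives in $T$. This is continuous in $(s,x)$, commutes with projection to $Z^{\rm an}$, and has $h_0=\mathrm{id}$.

Since $|T_i(h_s(x))|=\max(|T_i(x)|,s)$, the homotopy preserves both $W$ and $W\setminus Z^{\rm an}$, and $h_{r/2}$ maps the first into the second. So $h_{r/2}$ is a homotopy inverse to the inclusion. ∎

**Proposition 3.2.** There is a weak equivalence $|\Sigma|\to X^{\rm an}$, where $\Sigma$ is a finite connected simplicial complex of dimension at most $n$ with an intersection structure.

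*Proof.* We first reduce to a discretely valued field. Choose a nodal tower, a group $\Phi$ and a map $U'/\Phi\to U\subset X$ as in (A). By (C) and Lemma 3.1, $X^{\rm an}$ has the homotopy type of $|\Delta|/\Phi$.

The tower and the action descend to a finitely generated subring $A\subset K^\circ$. Enlarge $A$ so that $U'$, $U$ and the map between them descend to $\operatorname{Frac}A$, and so that $\mathfrak p=\{a\in A:|a|<1\}$ is nonzero. The noetherian local domain $A_{\mathfrak p}$ is dominated by a discrete valuation ring of $\operatorname{Frac}A$. Let $F$ be the corresponding completion, and let $K_1$ be a completed algebraic closure of $F$.

The special fibres of the towers over $K^\circ$ and $K_1^\circ$ come from the same equivariant tower over the residue field of $\mathfrak p$. By (C), both $U_K^{\rm an}$ and $U_{K_1}^{\rm an}$ have the homotopy type of $|\Delta|/\Phi$. So it suffices to treat $U_{K_1}$, which is defined over $F$.

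Apply (B) to $U_F$, obtaining a semistable scheme with an action of a finite group $\Phi'$. After a finite unramified extension, its strata are geometrically connected. Let $\Delta'$ be its dual complex. By (C) and Lemma 3.1, $U_{K_1}^{\rm an}$ has the homotopy type of $|\Delta'|/\Phi'$. Now apply Proposition 2.1. ∎

From now on, $\Sigma$ is a finite connected complex with an intersection structure, and $\Gamma=\pi_1(\Sigma)$.

## 4. The canonical multiplicative splitting

Let $E$ be a local system of real Hilbert spaces on $\Sigma$ with orthogonal monodromy. Write $E(\sigma)$ for its sections over $\sigma$. We identify $E(\sigma)$ with $E(\tau)$ by restriction when $\tau\subset\sigma$.

Give the alternating cochains $C^p(\Sigma,E)$ the Hilbert norm
$$\|c\|^2=\sum_{\dim\sigma=p}m(\sigma)|c(\sigma)|^2.$$
Let $\delta$ be the coboundary and $\delta^*$ its adjoint. Call $c$ **harmonic** if $\delta c=0$ and $\delta^*c=0$, and write $\mathcal H^p(E)$ for the harmonic $p$-cochains. Every cocycle is uniquely the sum of a harmonic cochain and an element of $\overline{\operatorname{im}\delta}$. If $E$ has finite rank, then $\mathcal H^p(E)\cong H^p(\Sigma,E)$.

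For $p\ge1$ and an oriented $(p-1)$-simplex $\tau$, define the $E(\tau)$-valued linear form
$$\lambda_\tau(c)=\sum_{w\in\operatorname{lk}\tau}c(w,\tau)\,x_w .$$
Geometrically, this is the Gysin image of $c$ on $Y_\tau$. The definition of the adjoint gives
$$m(\tau)\,\delta^*c(\tau)=I(x_\tau\lambda_\tau(c)).\tag{4.1}$$

**Lemma 4.1.** For $p\ge1$ and every $c\in C^p(\Sigma,E)$,
$$\sum_{\dim\tau=p-1}I\big(x_\tau\langle\lambda_\tau(c),\lambda_\tau(c)\rangle\big)=-\|\delta c\|^2 .$$
If $c$ is harmonic, then each $\lambda_\tau(c)$ is null at $\tau$.

*Proof.* The left side is
$$\sum_\tau\sum_{w,u\in\operatorname{lk}\tau}\langle c(w,\tau),c(u,\tau)\rangle\, I(x_\tau x_wx_u).$$
Let $\sigma$ range over $p$-simplices and $\theta$ over $(p+1)$-simplices. By (I1) and (I2), the terms with $w=u$ sum to
$$\sum_\sigma|c(\sigma)|^2\sum_{w\in\sigma}I(x_\sigma x_w)=-\sum_\theta m(\theta)\sum_{\sigma\subset\theta}|c(\sigma)|^2 .$$
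The other terms sum to
$$\sum_\theta m(\theta)\sum_{w\ne u\in\theta}\langle c(w,\tau),c(u,\tau)\rangle ,$$
where the pairs $(w,u)$ are ordered and $\tau=\theta\setminus\{w,u\}$.

On the other hand, $\delta c(u,w,\tau)=c(w,\tau)-c(u,\tau)+\cdots$. Expanding the square gives
$$|\delta c(\theta)|^2=\sum_{\sigma\subset\theta}|c(\sigma)|^2-\sum_{w\neq u\in\theta}\langle c(w,\tau),c(u,\tau)\rangle .$$
This proves the identity.

If $c$ is harmonic, each summand in the identity is nonpositive by (4.1) and (I3), and their sum is zero. The equality case of (I3) gives the last assertion. ∎

To multiply cocycles, we view them as differential forms. Let $T_\sigma$ be the tangent space of $\sigma$, spanned by the differences of its vertices. A **constant $p$-form** is a family $\omega_\sigma\in\bigwedge^pT_\sigma^*\otimes E(\sigma)$ compatible with restriction to faces. It is a closed polynomial form in Sullivan's sense. Integration sends it to the cocycle
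$$c(v_0,\dots,v_p)=\tfrac1{p!}\,\omega(v_1-v_0,\dots,v_p-v_0).$$

This is a bijection from constant forms to cocycles. Indeed, on one simplex with a chosen vertex $v$, both are freely determined by their values on the $p$-faces containing $v$. We identify the two from now on.

Let $\omega$ be a constant $p$-form with $p\geq1$. For any simplex $\tau$, any vertex $v\in\tau$ and any $t=(t_1,\dots,t_{p-1})\in T_\tau^{\,p-1}$, put
$$\Lambda(\omega;\tau,v,t)=\sum_{w:\ \tau\cup\{w\}\in\Sigma}\omega_{\tau\cup\{w\}}(w-v,t_1,\dots,t_{p-1})\,x_w .$$
The sum includes the vertices $w\in\tau$. Call $\omega$ **balanced** if every such linear form is null at $\tau$. All constant $0$-forms are balanced by convention.

**Proposition 4.2.** A constant form is harmonic if and only if it is balanced.

*Proof.* The case $p=0$ is clear. Let $p\ge1$, and let $c$ be the cocycle of $\omega$.

The form $\Lambda(\omega;\tau,v,t)$ is multilinear and alternating in $t$. So it suffices to consider $t_i=v_i-v$, where $\tau_0=(v,v_1,\dots,v_{p-1})$ is a $(p-1)$-face of $\tau$. If $\tau\cup\{w\}$ is a simplex, the coefficient of $x_w$ is then zero for $w\in\tau_0$, and is $-p!\,c(w,\tau_0)$ otherwise. By (I1), the remaining variables do not contribute after multiplication by $x_\tau$. Hence for every polynomial $P$,
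$$I\big(x_\tau\Lambda(\omega;\tau,v,t)P\big)=-p!\,I\big(x_\tau\lambda_{\tau_0}(c)P\big).$$

If $c$ is harmonic, the right side vanishes by Lemma 4.1, because $x_{\tau_0}$ divides $x_\tau$. Conversely, if $\omega$ is balanced, take $\tau=\tau_0$ and $P=1$. Then (4.1) gives $\delta^*c=0$. ∎

In finite rank, Proposition 4.2 says that each cohomology class has a unique balanced representative. This is our form of weight–monodromy. The next statement is the Leibniz rule.

**Theorem 4.3.** If $\omega\in\mathcal H^p(E)$ and $\eta\in\mathcal H^q(E')$, then $\omega\wedge\eta\in\mathcal H^{p+q}(E\,\widehat\otimes\,E')$, where $\widehat\otimes$ is the Hilbert tensor product.

*Proof.* The product is a constant form, so it suffices to show that it is balanced. We may assume $p+q\ge1$. The shuffle formula gives
$$(\omega\wedge\eta)(w-v,t)=\sum\pm\,\omega(w-v,t_A)\otimes\eta(t_B)+\sum\pm\,\omega(t_A)\otimes\eta(w-v,t_B).$$
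Here $(A,B)$ ranges over partitions of the indices of $t$ into sets of the appropriate sizes.

All the $t_i$ lie in $T_\tau$. So the factors $\eta(t_B)$ in the first sum and $\omega(t_A)$ in the second do not depend on $w$. Therefore
$$\Lambda(\omega\wedge\eta;\tau,v,t)=\sum\pm\,\Lambda(\omega;\tau,v,t_A)\otimes\eta_\tau(t_B)+\sum\pm\,\omega_\tau(t_A)\otimes\Lambda(\eta;\tau,v,t_B).$$
Every term on the right is null at $\tau$ by Proposition 4.2. ∎

## 5. Proofs of Theorems 2 and 3

Choose $\Sigma$ as in Proposition 3.2. We use the simplicial de Rham theorem [Su], including its standard version with local coefficients. It says that integration identifies the cohomology of polynomial forms with simplicial cohomology, taking wedge products to cup products.

**Proof of Theorem 2.** The weights $m(\sigma)$ are rational. So the space $\mathcal H^*_{\mathbb Q}$ of rational harmonic forms maps isomorphically to $H^*(\Sigma,\mathbb Q)$. By Theorem 4.3 it is a subalgebra, with zero differential, of Sullivan's algebra $A_{PL}(\Sigma)$. The inclusion is a quasi-isomorphism of commutative differential graded algebras, which proves formality.

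Restriction to simplices embeds $\mathcal H^*_{\mathbb Q}$ in $\prod_\sigma\bigwedge^*T^*_{\sigma,\mathbb Q}$, and $\dim T_\sigma\le n$. ∎

**Proof of Theorem 3.** (1) A nonzero element of $\mathcal H^d_{\mathbb Q}\cong\mathbb Q$ is nonzero on some $d$-simplex $\sigma$. So the graded ring homomorphism
$$H^*(M,\mathbb Q)\cong\mathcal H^*_{\mathbb Q}\longrightarrow\textstyle\bigwedge^*T^*_{\sigma,\mathbb Q}$$
is injective in degree $d$. By Poincaré duality, every nonzero graded ideal contains $H^d(M,\mathbb Q)$. Hence the kernel is zero.

(2) Intersection structures lift to finite covers, and $L^2$-Betti numbers are multiplied by the degree of the cover. So we may assume $M$ is oriented. Fix a simplicial cycle on $\Sigma$ representing $[M]$. For every local system $E$, cap product with it gives $H^j(\Sigma,E)\cong H_{d-j}(\Sigma,E)$.

For $\omega\in\mathcal H^p(E)$ with cocycle $c$, consider the chain $z_\omega=\sum_\sigma m(\sigma)c(\sigma)\,\sigma$. It is a cycle because $\delta^*c=0$. Evaluating $c$ on it, using the inner product of $E$, gives $\|\omega\|^2$. If $E$ has no nonzero invariant vectors, then $H_d(\Sigma,E)\cong H^0(\Sigma,E)=0$, so every $d$-cycle is a boundary. Thus
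$$H^0(\Sigma,E)=0\ \Longrightarrow\ \mathcal H^d(E)=0.\tag{5.1}$$

Now take $E=\ell^2(\Gamma)$, and suppose $0\ne\omega\in\mathcal H^p(E)$. Let $\operatorname{tr}:E\otimes E\to\mathbb R$ be the inner product, defined on the algebraic tensor product. Choose a cocycle $b\in C^{d-p}(\Sigma,E)$ Poincaré dual to $z_\omega$. Then
$$\langle\operatorname{tr}(\omega\cup b),[M]\rangle=\pm\|\omega\|^2\ne0 .$$
The left side is continuous in $b$ and vanishes when $b$ is a coboundary. So we may replace $b$ by its harmonic part $\eta$. By the de Rham theorem, $\int_{[M]}\operatorname{tr}(\omega\wedge\eta)\neq0$.

In particular $\omega\wedge\eta\ne0$. The algebraic tensor product injects into the Hilbert tensor product, so Theorem 4.3 gives a nonzero element of $\mathcal H^d(E\,\widehat\otimes\,E)$. But $E\,\widehat\otimes\,E=\ell^2(\Gamma\times\Gamma)$ has no nonzero invariant vectors, since $\Gamma$ is infinite. This contradicts (5.1).

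So all the reduced cohomology groups with coefficients in $\ell^2(\Gamma)$ vanish, and hence so do the $L^2$-Betti numbers. Their alternating sum is $\chi(M)$ [Lü, Theorem 1.35]. ∎

## 6. Harmonic maps

Let $\widetilde M$ be a complete simply connected Riemannian manifold of nonpositive curvature. It is a CAT(0) space, and each map $\log_y=\exp_y^{-1}$ is 1-Lipschitz. Let $G$ be a Lie group, possibly discrete, acting on $\widetilde M$ properly, cocompactly and isometrically.

Let $\widetilde V$ be the vertex set of the universal cover $\widetilde\Sigma$. Take a homomorphism $\rho:\Gamma\to G$ and a $\rho$-equivariant map $f:\widetilde V\to\widetilde M$. For adjacent vertices $v,w$, put
$$\xi_{vw}=\log_{f(v)}f(w),\qquad \ell_{vw}=|\xi_{vw}| .$$
Set both equal to zero for all other pairs, including $v=w$.

The length of an edge depends only on its image in $\Sigma$. The **energy** of $f$ is $\sum m(vw)\ell_{vw}^2$, summed over the edges of $\Sigma$. Call $f$ **harmonic** if $\sum_wm(vw)\xi_{vw}=0$ for every $v$, where $w$ ranges over the neighbours of $v$. By the first variation formula, an energy minimizer is harmonic.

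**Lemma 6.1.** Some limit $\rho'$ of conjugates of $\rho$ admits an equivariant harmonic map. If $G$ is discrete, then $\rho$ itself admits one.

*Proof.* Let $e(\rho)$ be the infimum of the energy. It is invariant under conjugation. It is also upper semicontinuous, because the energy is continuous in $\rho$ once the values of $f$ on orbit representatives are fixed.

Take a minimizing sequence $f_i$. Translate each $f_i$ by an element of $G$ so that $f_i(v_0)$ stays in a compact set, for a fixed vertex $v_0$. Now $f_i$ is equivariant for a conjugate $\rho_i$ of $\rho$. The edge lengths are bounded and the action is proper. So, along a subsequence, $f_i\to f$ and $\rho_i\to\rho'$ pointwise.

The map $f$ is $\rho'$-equivariant, with energy $e(\rho)=\lim e(\rho_i)\le e(\rho')$. It is therefore a minimizer. If $G$ is discrete, then $\rho_i=\rho'$ for large $i$, since $\Gamma$ is finitely generated. ∎

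The following is the nonlinear form of Lemma 4.1.

**Proposition 6.2.** Let $f$ be harmonic, let $\sigma$ be a simplex of $\widetilde\Sigma$, and let $v\in\sigma$. Then $\exp_{f(v)}$ preserves distances on the convex hull of $\{\xi_{vw}:w\in\sigma\}$. Any plane spanned by two of these vectors has sectional curvature zero.

*Proof.* In the following sums the indices are vertices of $\Sigma$, and the vectors $\xi_{vw}$ are computed in a chosen lift of the star of $v$. Put $c_{vwu}=I(x_vx_wx_u)$. These numbers are symmetric, and their sum over any one index is zero by (I2).

Harmonicity says that $I(x_v\lambda_v)=0$ for $\lambda_v=\sum_w\xi_{vw}x_w$. By (I3),
$$0\ \ge\ Q_v:=\sum_{w,u}c_{vwu}\langle\xi_{vw},\xi_{vu}\rangle=-\frac12\sum_{w,u}c_{vwu}|\xi_{vw}-\xi_{vu}|^2 .$$
Summing first over $v$ shows that $\sum_{v,w,u}c_{vwu}\ell_{wu}^2=0$. Hence
$$0\ \ge\ \sum_vQ_v=\frac12\sum_{v,w,u}c_{vwu}\big(\ell_{wu}^2-|\xi_{vw}-\xi_{vu}|^2\big).$$

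The bracket vanishes if two indices coincide. For distinct indices, $c_{vwu}=0$ unless they span a triangle. In that case $c_{vwu}>0$, and the bracket is nonnegative because $\log_{f(v)}$ is 1-Lipschitz. So the bracket vanishes on every triangle. Thus $\exp=\exp_{f(v)}$ preserves distances on the finite set $S=\{\xi_{vw}:w\in\sigma\}$.

We now pass to the convex hull. Let $a,b\in S$ and $0\le t\le1$. Let $z$ be the point at parameter $t$ on the geodesic from $\exp a$ to $\exp b$. Then $\log z$ lies within $t|a-b|$ of $a$ and within $(1-t)|a-b|$ of $b$. So it equals $a'=(1-t)a+tb$.

For $b'\in S$, the CAT(0) inequality gives $d(z,\exp b')\le|a'-b'|$. The reverse inequality holds because $\log$ is 1-Lipschitz. Hence $\exp$ preserves distances on $S\cup\{a'\}$. Any two points of the convex hull can be adjoined in finitely many such steps, which proves the first assertion.

Since $0\in S$, the second assertion follows from the standard expansion
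$$d(\exp s\xi,\exp s\xi')^2=s^2|\xi-\xi'|^2-\tfrac13\langle R(\xi,\xi')\xi',\xi\rangle s^4+O(s^5).\qquad∎$$

**Proof of Theorem 4.** Compose $g$ with the weak equivalence $|\Sigma|\to X^{\rm an}$. Let $\widetilde M$ be the universal cover of $M$, let $G=\pi_1(M)$, and let $\rho=\pi_1(g)$. Choose a $\rho$-equivariant harmonic map $f$ by Lemma 6.1. For a simplex $\sigma$ with a chosen vertex $v$, extend $f$ over $\sigma$ by
$$f\Big(\sum_{w\in\sigma}t_ww\Big)=\exp_{f(v)}\Big(\sum_{w\in\sigma}t_w\xi_{vw}\Big).$$
By Proposition 6.2, this extension sends segments to constant-speed geodesics. That property determines it from its values at the vertices. So the extensions glue to an equivariant map, which descends to $\bar f:|\Sigma|\to M$. Since $M$ is aspherical, $\bar f$ is homotopic to $g$.

(1) The image of $\bar f$ is a finite union of exponential images of convex polytopes. By Proposition 6.2, the curvature vanishes on the image of the interior of each $d$-dimensional polytope. The rest of the image has measure zero. If $M$ is not flat, its curvature is nonzero on a nonempty open set, so $\bar f$ misses a point. It is therefore zero on $H_d$.

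(2) If the curvature is negative, Proposition 6.2 shows that the vectors $\xi_{vw}$, $w\in\sigma$, are collinear. So the image of $\bar f$ is a finite union of geodesic arcs. Two sufficiently short geodesic arcs meet in at most a point or a subarc, so this union is a finite graph. Both assertions follow.

(3) Necessity follows from (1) with $\mathbb Z/2$ coefficients.

Conversely, let $M$ be flat. By Bieberbach's theorems, $M\cong(\mathbb R^d/\mathbb Z^d)/\Phi$ for a finite group $\Phi$ acting freely by affine maps. After moving the origin, these maps have the form $x\mapsto Bx+a/r$, with $B\in\mathrm{GL}_d(\mathbb Z)$, $a\in\mathbb Z^d$ and a fixed integer $r\geq1$.

Choose $q\in K$ with $0<|q|<1$, and let $A$ be the $d$-th power of the Tate curve $\mathbb G_m/q^{r\mathbb Z}$. The formulas $z\mapsto q^az^B$ define an action of $\Phi$ on $A$. The retraction $A^{\rm an}\to\mathbb R^d/\mathbb Z^d$ is equivariant and is a homotopy equivalence. Hence $\Phi$ acts freely on $A$. The quotient $A/\Phi$ is smooth and projective, and its analytification has the homotopy type of $M$. ∎

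**Proof of Theorem 1.** Base change to the valuation ring of a completed algebraic closure $K$ of the fraction field. The special fibre is unchanged. By (C), its dual complex is homotopy equivalent to $\mathcal X_K^{\rm an}$.

A closed surface $M$ with $\chi(M)<0$ has infinite fundamental group, so Theorem 3(2) gives the first assertion. Such a surface also has a hyperbolic metric. By Theorem 4(2), every map from the dual complex to $M$ is zero on $H_2(-,\mathbb Z/2)$. So the identity of $M$ cannot factor through the dual complex up to homotopy. ∎

**Proof of Theorem 5.** Let $\widetilde M$ be the symmetric space of $G$. For $y\in\widetilde M$, identify $T_y\widetilde M$ with the $(-1)$-eigenspace $\mathfrak p_y\subset\operatorname{Lie}G$ of the Cartan involution at $y$. Geodesics from $y$ have the form $t\mapsto e^{tA}y$ with $A\in\mathfrak p_y$. A plane in $\mathfrak p_y$ has curvature zero exactly when its elements commute.

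Since $G$ is connected, the representation $\rho'$ of Lemma 6.1 lies in the same component as $\rho$. So we may assume that $\rho$ admits a harmonic map $f$.

For an oriented edge $vw$ of $\widetilde\Sigma$, let $A_{vw}\in\mathfrak p_{f(v)}$ be the unique element with $e^{A_{vw}}f(v)=f(w)$. Then
$$A_{wv}=-A_{vw},\qquad A_{\gamma v,\gamma w}=\operatorname{Ad}(\rho(\gamma))A_{vw}.$$

Let $vwu$ be a triangle. By Proposition 6.2, $A_{vw}$ and $A_{vu}$ commute. So $A_{vu}-A_{vw}$ lies in $\operatorname{Ad}(e^{A_{vw}})\mathfrak p_{f(v)}=\mathfrak p_{f(w)}$, and its exponential carries $f(w)$ to $f(u)$. It therefore equals $A_{wu}$. Consequently
$$e^{tA_{wu}}e^{tA_{vw}}=e^{tA_{vu}}\qquad(0\le t\le1).$$

Since $\widetilde\Sigma$ is simply connected, there is a unique map $h_t:\widetilde V\to G$ with $h_t(v_0)=1$ and $h_t(w)=e^{tA_{vw}}h_t(v)$ for every edge $vw$. Put
$$\rho_t(\gamma)=h_t(\gamma v)^{-1}\rho(\gamma)\,h_t(v).$$
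By equivariance of $A$, this expression is unchanged when $v$ is replaced by a neighbour. So it is independent of $v$, and it follows that $\rho_t$ is a homomorphism. It is continuous in $t$, and $\rho_0=\rho$.

At $t=1$ we have $h_1(v)f(v_0)=f(v)$ for every $v$. Hence $\rho_1(\Gamma)$ fixes $f(v_0)$ and lies in a compact subgroup. This proves the first assertion.

Now suppose $\Gamma$ is a higher-rank lattice as in the statement. The complexified adjoint representation of $\Gamma$ is semisimple by Borel density, and it is unbounded. Choose an unbounded irreducible summand $\rho:\Gamma\to\mathrm{GL}_r(\mathbb C)$.

Margulis proved that $H^1(\Gamma,V)=0$ for every finite-dimensional complex representation $V$ [Ma, §IX.6]. By Weil's criterion [We], the conjugacy class of $\rho$ is therefore open in $\operatorname{Hom}(\Gamma,\mathrm{GL}_r(\mathbb C))$. It is closed because $\rho$ is irreducible. So it is a connected component consisting of unbounded representations, which contradicts the first assertion. ∎
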